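\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{alphthrm}{Theorem}
\renewcommand{\thealphthrm}{\Alph{alphthrm}}
\newtheorem{alphcor}[alphthrm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thrm]{Example}
\newtheorem{notn}[thrm]{Notation}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathbb C}
\newcommand{\Aff}{\mathbb A}
\newcommand{\sh}{\varepsilon}
\newcommand{\wed}{{\textstyle\bigwedge}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1.} \emph{#2}}

\begin{document}

\title{Seshadri constants of exterior powers of the tangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
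Fulger and Murayama proved in several cases that a smooth projective variety whose tangent bundle has positive Seshadri constant at one point is a projective space. We weaken the hypothesis to positivity of an exterior power. If $\sh(\bigwedge^2TX;x)>0$ at a single point and $\dim X\ge5$, then in every characteristic $X$ is a projective space, a fibration in projective spaces over a curve, or a modification at finitely many points of an explicit weighted hypersurface. Over $\CC$ we prove this in every dimension $n\ge3$ and for all higher exterior powers, with optimal thresholds. It follows from a classification of the projective manifolds whose free rational curves of least degree have anticanonical degree at least $n$. We assume neither that $X$ is Fano nor anything about its Picard number.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field $k$. The Seshadri constant of a vector bundle $\mathcal V$ at a closed point $x$ can be computed on curves \cite[\S3.3]{FM}:
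\begin{equation}\label{eq:sesh}
\sh(\mathcal V;x)=\inf_{x\in C\subset X}\frac{\overline\mu_{\min}(\nu^*\mathcal V)}{\operatorname{mult}_xC}.
\end{equation}
Here $\nu$ is the normalization of $C$, and $\overline\mu_{\min}$ is the least slope of a quotient, normalized over all Frobenius pullbacks in positive characteristic. Fulger and Murayama \cite[Theorem A]{FM} prove that $\sh(TX;x)>0$ forces $X\simeq\PP^n$ if $X$ is Fano, if $X$ is a surface, or if $\operatorname{char}k=0$ and $x$ is general. They conjecture that no such condition is needed.

In this paper we go past the projective space. We study all exterior powers $\bigwedge^rTX$, at an arbitrary point, and find the varieties that appear one step below $\PP^n$. Throughout, $n\ge3$, and
\[
c_r=r\quad(1\le r<n),\qquad c_n=n+1.
\]

\subsection{Examples}

\begin{ex}[Projective spaces and quadrics]\label{ex:PQ}
The bundle $(\bigwedge^rT\PP^n)(-c_r)$ is globally generated and has a trivial quotient on every line. Hence $\sh(\bigwedge^rT\PP^n;x)=c_r$. On a smooth quadric $Q$ the same holds for $(\bigwedge^rTQ)(1-c_r)$, so $\sh(\bigwedge^rTQ;x)=c_r-1$.
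\end{ex}

\begin{ex}[Blow-ups]\label{ex:blowup}
Let $X$ be the blow-up of $\PP^n$ along a smooth subvariety $A$ of codimension $m\in\{2,3\}$ that lies in a hyperplane $\Pi$. If $x\notin\Pi$ and $r\ge m-1$, then
\[\sh(\wed^rTX;x)=c_r-m+1.\]
(Local sections of $\bigwedge^rT\PP^n$ acquire poles of order at most $m-1$ on $X$. Multiplying by a power of the equation of $\Pi$, we get a map $\OO(c_r-m+1)^{\oplus N}\to\bigwedge^rTX$ that is onto away from $\Pi$. This gives ``$\ge$''. A line joining $x$ to $A$ gives ``$\le$''.)
\end{ex}

For a form $P(t_1,\dots,t_n)$ of degree $d\ge2$, put
\[
Y_P=\{t_0w=P(t_1,\dots,t_n)\}\subset\PP(1^{n+1},d-1).
\]
Suppose that $\{P=0\}\subset\PP^{n-1}$ is smooth. Then $Y_P$ is a smooth quadric if $d=2$, and has exactly one singular point if $d\ge3$. It is obtained from Example \ref{ex:blowup}, with $A=\{t_0=P=0\}$, by contracting the strict transform of $\Pi$.

\subsection{Results}
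We say that $X$ is of type (a), (b), or (c) if, respectively:
\begin{enumerate}
\item[(a)] $X\simeq\PP^n$;
\item[(b)] $X$ has a morphism onto a smooth curve with general fiber $\PP^{n-1}$;
\item[(c)] for some smooth hypersurface $\{P=0\}\subset\PP^{n-1}$ of degree at least $2$, there is a birational morphism $X\to Y_P$ that is an isomorphism over the complement of a finite set.
\end{enumerate}

\begin{alphthrm}\label{thrm:A}
Let $X$ be a smooth projective variety of dimension $n\ge3$ over $k$, let $x\in X$ be any closed point, and let $1\le r\le n$.
\begin{enumerate}
\item[\textup{(1)}] If $\sh(\bigwedge^rTX;x)>c_r-1$, then $X\simeq\PP^n$.
\item[\textup{(2)}] Let $r\ge2$. Assume either that $k=\CC$, or that $n\ge5$ and $r\le n-2$. If
\[\sh(\wed^rTX;x)>c_r-2,\]
then $X$ is of type \textup{(a)}, \textup{(b)}, or \textup{(c)}. In particular, if $X$ has Picard number one, then it is $\PP^n$ or a smooth quadric.
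\end{enumerate}
\end{alphthrm}

Part (1) is the easier one, and for $r=1$ it is the statement conjectured in \cite{FM}. The main result is part (2), whose hypothesis for $r=2$ is simply $\sh(\bigwedge^2TX;x)>0$. Both thresholds are optimal, and type (b) and every $Y_P$ occur, by Example \ref{ex:blowup}. Indeed, the blow-up of a linear space of codimension $3$ attains $c_r-2$. It is of none of the three types, since its only nontrivial contractions are onto $\PP^n$ and $\PP^2$.

Over $\CC$, only the anticanonical degrees of rational curves matter, and the list has an exact numerical characterization.

\begin{alphthrm}\label{thrm:B}
For a complex projective manifold $X$ of dimension $n\ge3$, the following are equivalent:
\begin{enumerate}
\item[\textup{(i)}] $X$ is uniruled, and for some ample divisor $H$, every free rational curve $C$ of least $H$-degree satisfies $-K_X\cdot C\ge n$;
\item[\textup{(ii)}] $X$ is of type \textup{(a)}, \textup{(b)}, or \textup{(c)}.
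\end{enumerate}
These conditions hold if some point $x$ lies on a rational curve, and $-K_X\cdot C\ge n$ for all rational curves $C$ through $x$.
\end{alphthrm}

\begin{alphcor}\label{cor:C}
Let $X$ be a complex Fano manifold of dimension $n\ge3$, and let $2\le r\le n$. Then $\sh(\bigwedge^rTX;x)>c_r-2$ for some $x$ if and only if $X$ is $\PP^n$, a quadric, or the blow-up of $\PP^n$ along a smooth hypersurface of degree at most $n$ in a hyperplane. At such a point, the Seshadri constant equals $c_r$ or $c_r-1$.
\end{alphcor}

Two things are not settled here. In positive characteristic, we do not prove Theorem \ref{thrm:A}(2) for $r\ge n-1$ or for $n\le4$. Outside the Fano case, we do not determine which varieties of types (b) and (c) satisfy the Seshadri inequality.

\subsection{Earlier work}
Cho and Sato \cite{CS} characterize $\PP^n$ and the quadric by ampleness of $\bigwedge^2TX$. Theorem \ref{thrm:A}(2) for $r=2$ replaces ampleness by positivity at one point. For $r=n$ and $X$ Fano, part (1) is known from \cite{BS,LZ,Zhu}. The hypersurfaces $Y_P$ appear in the classification of Fano varieties with $\sh(-K_X;x)=n$ by Liu and Zhuang \cite{LZ}.

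Theorem \ref{thrm:B} is the next case after the characterization of $\PP^n$ by Cho, Miyaoka, and Shepherd-Barron \cite{CMSB}, and it addresses the classification problem raised in \cite[Remark 5.2]{LMZ}. For Fano manifolds of Picard number one, the corresponding statement is in Miyaoka's paper \cite{Miy}. Dedieu and H\"oring \cite{DH} found a gap in its proof, and proved the version where the degree bound holds for all rational curves; see also \cite{LM}. Casagrande and Druel \cite{CD} treat Fano manifolds of higher Picard number. Hwang \cite{Hwa} assumes that $n\ge4$ and that the variety of minimal rational tangents is a smooth hypersurface. He shows that $X$ is then birational to a finite quotient of an explicit variety, and is a quadric if the Picard number is one. In Theorem \ref{thrm:B}, that smoothness is proved rather than assumed, the finite group is shown to be trivial, and the birational map is a morphism.

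Our arguments start from Mori's family of minimal curves through a point \cite{Mor}. The use of curves of twice the minimal degree goes back to \cite{Miy,DH}, and the analytic continuation in \S\ref{sec:end} follows Hwang and Mok \cite{HM01}. The main new step is Proposition \ref{prop:flat}. It constructs coordinates in which all minimal curves are straight lines, by intersection theory on a space of three-pointed stable maps.

\section{Background and notation}

We fix an ample $\mathbb Q$-divisor $H$ on $X$, and \emph{degree} means $H$-degree. For $f\colon\PP^1\to X$ we write $f^*TX=\bigoplus\OO(a_i)$ with $a_1\le\dots\le a_n$. See \cite[II.3]{Kol} for free and very free curves.

\subsection{Stable maps}
All stable maps have genus zero. The marked points are $p_i$, the evaluation maps are $\ev_i$, and the cotangent lines are $\psi_i$. A node has \emph{type $1|23$} if it separates $p_1$ from $p_2$ and $p_3$, and similarly for other types. The corresponding boundary divisor $\Delta_{1|23}$ is a sum of divisors $\Delta$, indexed by the degree $\delta_1(\Delta)$ of the side containing $p_1$. All these divisors are pulled back from the space of stable maps to a projective space.

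\begin{lem}\label{lem:psi}
Let $S$ be an irreducible complete family of stable maps whose general member has smooth domain.
\begin{enumerate}
\item[\textup{(i)}] We have $\psi_1+\psi_2\sim\Delta_{1|2}$ and $\psi_1\sim\Delta_{1|23}$.
\item[\textup{(ii)}] If $\ev_1$ is constant, then $\psi_1$ is nef. It is also big if the general member is birational onto its image, and is determined by that image up to finitely many choices.
\item[\textup{(iii)}] If $\ev_1$ and $\ev_2$ are constant, then $\sum_{1|23}\delta_1(\Delta)\Delta\equiv\sum_{2|13}\delta_2(\Delta)\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $m$ be the total degree. The relations in (i) are standard. If $\ev_1$ and $\ev_2$ are constant, then $m\psi_1\equiv\sum_{1|2}\delta_2(\Delta)\Delta$ by \cite[Theorem 1]{LP}. Together with (i), this gives (iii).

If $\ev_1$ is constant, then by \cite[\S2.2]{Pan} the class $m^2\psi_1$ is the pullback of an ample class on the Chow variety plus an effective boundary divisor. This gives bigness. To check nefness on a curve in $S$, cut its general member at the nodes and keep the component containing $p_1$. Apply the same formula if that component is not contracted. If it is, use the nefness of $\psi_1$ on the moduli space of pointed curves.
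\end{proof}

\begin{lem}\label{lem:tangent}
Let $f\colon\PP^1\to X$ be a morphism and $\lambda\colon f^*TX\to\OO(a)$ a map with $a\le0$. Let $B$ be a smooth projective curve of two-pointed stable maps with $\deg\psi_1>0$ and with no nodes of type $1|2$. Suppose $\ev_2=f\circ t$ for some $t\colon B\to\PP^1$. Then $\lambda$ kills the derivative at $p_2$ of every member of $B$.
\end{lem}

\begin{proof}
Applying $\lambda$ to the derivative gives a section of $\psi_2\otimes t^*\OO(a)$. This bundle has negative degree, because $\psi_2\equiv-\psi_1$.
\end{proof}

\subsection{Lines}
\begin{notn}\label{notn:lines}
Let $x$ be a point on a rational curve. Scale $H$ so that the least degree of a rational curve through $x$ is $1$. Let $X^\circ\ni x$ be the open set of points that lie on no rational curve of degree less than $1$. A \emph{line} is a rational curve of degree $1$ that meets $X^\circ$. It is \emph{standard} if $f^*TX=\OO(2)\oplus\OO(1)^{n-2}\oplus\OO$.

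For $z\in X^\circ$, let $M_z$ be the projective scheme of stable maps of degree $1$ with one marked point sent to $z$. All of them have domain $\PP^1$ and are birational onto their images. The universal curve $U_z\to M_z$ is a $\PP^1$-bundle, with a section $\sigma$ and a map $e\colon U_z\to X$.
\end{notn}

Let $M$ be an irreducible component of $M_z$, with curve class $\beta$ and universal curve $U$. The cotangent line $\psi$ is ample on $M$, by the formula used for Lemma \ref{lem:psi}(ii). For every divisor $N$ on $X$ we have $e^*N\equiv(N\cdot\beta)(\sigma+\psi)$, as one checks on the fibers and on $\sigma$. Hence $e$ contracts only curves in $\sigma$, every curve in $e(U)$ is numerically proportional to $\beta$, and
\begin{equation}\label{eq:dim}
-K_X\cdot\beta-2\le\dim M\le n-1.
\end{equation}

The derivative at the marked point is a section of $T_zX\otimes\psi$. A member of $M$ is \emph{ramified} if this section vanishes there. If no member is ramified, we get a finite \emph{tangent map} $\tau\colon M\to\PP^{n-1}$. At a free line, $M$ is smooth, and $d\tau$ is injective exactly when $a_n=2$ and $a_{n-1}\le1$.

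Suppose that $(M,\psi)$ is a projective space or a smooth hypersurface with its hyperplane bundle, and that $H^1(M,\psi)=0$. Then $U=\PP(\OO\oplus\psi)$, so $e$ factors through a finite map
\[j\colon Z\longrightarrow X\]
from the projective cone $Z$ over $M$. At a point of a free ruling other than the vertex, the image of $dj$ is the fiber of $\bigoplus_{a_i>0}\OO(a_i)$. At the vertex, it is the span of the derivatives of the members of $M$.

\subsection{The hypersurfaces $Y_P$}\label{sec:YP}
Let $P$ be irreducible of degree $d\ge2$, and let $A=\{P=0\}\subset\PP^{n-1}$. The coordinate ring of $Y_P$ is factorial. Thus the class group is generated by $\OO(1)$, and $-K_{Y_P}=\OO(n)$. The open set $\{t_0\ne0\}$ is $\Aff^n$, and translations extend to automorphisms of $Y_P$.

The ample Cartier divisor $Z_0=\{w=0\}\in|\OO(d-1)|$ is the cone in $\PP^n$ over $A$ with vertex $0\in\Aff^n$. The variety $Y_P$ is smooth along $Z_0$ if and only if $A$ is smooth. Let $Z_b$ be the translate of $Z_0$ by $b\in\Aff^n$. It has multiplicity $d$ at $b$, so \emph{a curve $C$ through $b$ with $\OO(1)\cdot C\le1$ is a ruling of $Z_b$}.

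\begin{lem}[No quotients]\label{lem:quot}
Use Notation \ref{notn:lines}, and assume that $A$ is smooth. Let $G\subset\operatorname{Aut}Y_P$ be a finite group acting freely outside a finite set. Let $\pi\colon X\to Y=Y_P/G$ be a birational morphism that is an isomorphism over the complement of a finite set. If $H$ has degree $1$ on a general ruling of a general $Z_b$, then $G$ is trivial.
\end{lem}

\begin{proof}
Let $L$ be the $\mathbb Q$-divisor class on $Y$ that pulls back to $\OO(1)$. By the negativity lemma, $H\equiv\pi^*L-F$, where $F$ is effective and its support is the exceptional locus of $\pi$.

Suppose $g\in G$ has prime order $q$. We construct a curve $c\colon\PP^1\to Y_P$ through a general point, equivariant for a faithful action of $\langle g\rangle$ on $\PP^1$ that fixes $\infty$, with $\deg c^*\OO(1)\le q$. This suffices. Indeed, $c$ descends to a rational curve in $Y$ of $L$-degree at most $1$. It passes through the image of the fixed point $c(\infty)$, which is singular by purity of the branch locus. Its strict transform therefore meets $F$, so has degree less than $1$. But it meets $X^\circ$, a contradiction.

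We may assume that $g$ acts on $\Aff^n$ by an affine map whose linear part preserves $P$ up to a scalar. For $d\ge3$ this is automatic: $g$ acts on the coordinate ring, and the coefficient of $w$ in the relation is $t_0$. For $d=2$, the element $g$ has a fixed point because $\chi(\OO_{Y_P})=1$, and we move that point to $(0:\dots:0:1)$.

It is now enough to find an equivariant polynomial map $c\colon\Aff^1\to\Aff^n$ through a general point $b$, with $\deg c<q$ and $m:=\deg P(c)\le(d-1)q$.

If $q\ne\operatorname{char}k$, translate and diagonalize so that $g=\operatorname{diag}(\zeta^{e_i})$ with $0\le e_i<q$. Choose the primitive $q$-th root of unity $\zeta$ so that $P\circ g$ is $P$ or $\zeta^{-1}P$. Put $c(t)=(b_it^{e_i})_i$. Then $m\equiv0$ or $-1\pmod q$, and $m\le d(q-1)<dq-1$. Hence $m\le(d-1)q$.

If $q=\operatorname{char}k$, view $g$ as a linear map on the coordinates $t_0,\dots,t_n$, so that $(g-1)^q=0$. Put $c(t)=\sum_{i<q}\binom ti(g-1)^ib$. Then $c(t+1)=gc(t)$. Since $P\circ g-P$ has degree less than $d$, the polynomial $P(c(t+1))-P(c(t))$ has degree at most $(d-1)(q-1)$. If $q\nmid m$, this gives $m\le(d-1)(q-1)+1\le(d-1)q$. If $q\mid m$, use $m<dq$.
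\end{proof}

\section{Characterizations of projective space}

Over $\CC$, the next statement follows from \cite{CMSB}. We need it in all characteristics.

\begin{prop}\label{prop:Pn}
Use Notation \ref{notn:lines}. Suppose that some line through $x$ has anticanonical degree at least $n+1$, and that one of the following holds:
\begin{enumerate}
\item[\textup{(i)}] no member of $M_x$ is ramified;
\item[\textup{(ii)}] every member of $M_x$ has $a_1\ge0$ and $a_2\ge1$.
\end{enumerate}
Then $X\simeq\PP^n$.
\end{prop}

\begin{proof}
By \eqref{eq:dim}, some component $M$ of $M_x$ has dimension $n-1$. Its members cover $X$, so $X$ has Picard number one and all lines have anticanonical degree $n+1$. Let $V\subseteq T_xX$ be the span of the derivatives of the members of $M$.

Assume first that $V=T_xX$. This holds in case (i), since $\tau$ is finite. Suppose that some $f\in M$ has a quotient $\lambda\colon f^*TX\to\OO(a)$ with $a\le0$. Take $f'\in M$ with a different image, whose derivative at $x$ is not killed by $\lambda$. Choose a point $z\in X^\circ$ on $f'$ but not on $f$. Since $U_z$ has pure dimension $n$, the fiber product of $e\colon U_z\to X$ and $f$ contains a curve through the point given by $f'$ and $x$. Lemma \ref{lem:tangent} applies to the normalization of this curve, and gives a contradiction.

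Thus $f^*TX=\OO(2)\oplus\OO(1)^{n-1}$ for all $f\in M$, and we conclude as in \cite{Mor}. The map $\tau$ is \'etale, so $M\simeq\PP^{n-1}$, and $j\colon\PP^n\to X$ is \'etale. Every automorphism of $\PP^n$ has a fixed point, so $j$ is an isomorphism.

It remains to exclude $V\ne T_xX$ in case (ii). All lines through $x$ are free, so $M$ is smooth. On the smooth space of parametrized members of $M$, the differential of $f\mapsto f'(0)\in V$ has image the fiber of $\bigoplus_{a_i>0}\OO(a_i)$. Hence $\dim V=n-1$, every member has $a_1=0$, and $f\mapsto f'(0)$ is smooth. Consequently, linearly independent members of the linear system $V^\vee\subset H^0(M,\psi)$ meet transversely. Its base scheme consists of $\psi^{n-1}$ reduced points. Blowing them up gives a smooth family of connected curves over $\PP^{n-2}$, and the exceptional divisors are sections with normal bundle $\OO(-1)$.

A smooth family of curves of positive genus over $\PP^1$ has no negative section, since it is isotrivial \cite{Szp}. So the fibers are rational. A ruled surface has at most one negative section, and it follows that $(M,\psi)\simeq(\PP^{n-1},\OO(1))$. Now the differential of $j\colon\PP^n\to X$ has rank $n-1$ everywhere. Its kernel is a line subbundle $\OO(m)\subset T\PP^n$, with $m\le1$. This is impossible, because $c_n(T\PP^n(-m))>0$.
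\end{proof}

\section{Standard lines}

We keep Notation \ref{notn:lines}, and $k$ has arbitrary characteristic. Suppose that all members of a component $M$ of $M_x$ are standard, and that $\tau$ embeds $M$ as a hypersurface $A$ of degree $d$. Suppose also that $n\ge4$ or $d=1$. Then $j\colon Z\to X$ is defined and unramified. We have $\operatorname{Pic}Z=\mathbb Z\cdot\OO(1)$, and by adjunction the normal bundle of $j$ is $\OO(d-1)$.

\begin{lem}\label{lem:linear}
If $d=1$, then $X$ is of type \textup{(b)}.
\end{lem}

\begin{proof}
Here $Z=\PP^{n-1}$ and $H^1(j^*TX)=0$. So $j$ extends to an \'etale map $Z\times T\to X$, for a smooth pointed curve $T$. The scheme $W=Z\times_X(Z\times T)$ is \'etale over the first factor $Z$ and proper over $T$.

No component of $W$ dominates $T$. Otherwise, a $1$-form on the base of its Stein factorization would give a nonzero section of the pullback of $\Omega_Z$ to a general fiber. That fiber is projective of dimension $n-2\ge1$, and $TZ$ is ample, so this is impossible.

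Hence $Z\times_XZ$ is open in $W$, and so is finite \'etale over $Z$. It is then a disjoint union of graphs of automorphisms. Each graph meets the diagonal, so there is only one, and $j$ is an embedding.

Thus $j(Z)\simeq\PP^{n-1}$ has trivial normal bundle, and moves in a family over a smooth projective curve. A general member is disjoint from all the other members. The total space therefore maps to $X$ by a finite birational morphism, which is an isomorphism.
\end{proof}

\begin{thrm}\label{thrm:standard}
If $n\ge4$ and all lines through $x$ are standard, then $X$ is of type \textup{(b)} or \textup{(c)}.
\end{thrm}

\begin{proof}
The hypothesis on $x$ is open in $X^\circ$. On each component $M$ of $M_x$ the tangent map is unramified. It is an embedding by \cite{FH}, since $2(n-2)>n-1$. By Lemma \ref{lem:linear}, we may assume that the image $A=\{P=0\}$ has degree $d\ge2$.

\step{1}{There is a rational map $\phi\colon Y_P\dashrightarrow X$ that extends $j$ and is \'etale along $Z_0$.}

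An unramified morphism factors canonically as a closed immersion followed by an \'etale map of algebraic spaces \cite{Ryd}. Let $\mathfrak X$ be the resulting formal neighborhood of $Z$. Since $Z$ is a hypersurface of dimension at least $3$, the groups $H^1(Z,\OO(i))$ and $H^2(Z,\OO(i))$ vanish for all $i$. Hence $\operatorname{Pic}\mathfrak X=\operatorname{Pic}Z$, and sections lift from $Z$ to $\mathfrak X$.

Let $R=\bigoplus_iH^0(\mathfrak X,\OO(i))$, and let $w\in R_{d-1}$ be the equation of $Z$. Then $R/wR=k[t_0,\dots,t_n]/(P)$. Since $w$ is not a zero divisor, $R=k[t_0,\dots,t_n,w]/(P-lw)$ with $l$ of degree one. Moreover, $\mathfrak X$ is the completion of $\operatorname{Proj}R$ along $\{w=0\}$. As $\mathfrak X$ is smooth at the vertex of $Z$, the form $l$ does not vanish there, and we may take $t_0=l$. Thus $\operatorname{Proj}R=Y_P$.

The sections of a very ample bundle on $X$ pull back to elements of $R$, and these define $\phi$. Let $Y^\circ$ be the largest open set on which $\phi$ is an \'etale morphism. It contains the ample divisor $Z_0$, so its complement is finite.

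\step{2}{The scheme $M_x$ is irreducible.}

Let $Z'\to X$ be the cone given by any component of $M_x$. Let $W$ be the connected component of $Z'\times_XY^\circ$ that contains the pair of vertices. It is open in the normalization $\overline W$ of $Z'$ in $k(W)$. The preimage $\Sigma\subset W$ of $Z_0$ is complete, and has a component $\Sigma_0$ of dimension at least $n-2$.

Since $Z'\subset\PP^n$ and $\dim(\overline W\times\Sigma_0)\ge2n-3>n$, the connectedness theorem \cite{FH} shows that $\overline W\times_{Z'}\Sigma_0$ is connected. The diagonal copy of $\Sigma_0$ is open and closed in it, because $W\to Z'$ is \'etale. Therefore $\overline W\to Z'$ has degree one.

So $W$ is an open subset of $Z'$ that contains the vertex and an ample divisor, and its complement is finite. A general ruling of $Z'$ thus lifts to a curve in $Y^\circ$ through $0$, of anticanonical degree $n$. By \S\ref{sec:YP} it is a ruling of $Z_0$. Hence the given component is $M$.

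\step{3}{The map $\phi$ is birational, and its inverse is a morphism.}

Let $x'\in X$ be general, and let $b_1,b_2\in\phi^{-1}(x')$. The cones $Z_{b_i}$ lie in $Y^\circ$. By Step 2 at $x'$, both are identified over $X$ with the cone of lines through $x'$. This identification extends to their formal neighborhoods, hence to the rings $R$. We get $g\in\operatorname{Aut}Y_P$ with $\phi g=\phi$ and $g(b_1)=b_2$.

The group $G$ of automorphisms with $\phi g=\phi$ therefore has order $\deg\phi$. It acts freely on $Y^\circ$, and $Y^\circ/G\to X$ is an open immersion. The very ample divisors on $Y_P/G$ that lie in $Y^\circ/G$ span a base-point-free system on $X$. It defines a morphism $X\to Y_P/G$ that is an isomorphism over $Y^\circ/G$. By Lemma \ref{lem:quot}, $G$ is trivial.
\end{proof}

\section{Flat coordinates}

In this section $k=\CC$, and lines are not assumed to be standard.

\begin{thrm}\label{thrm:numerical}
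If $X$ is uniruled and all free rational curves of least degree have anticanonical degree $n$, then $X$ is of type \textup{(b)} or \textup{(c)}.
\end{thrm}

Let $x,y,z$ be very general points, and use Notation \ref{notn:lines}. Every rational curve through one of these points is free, and every one through two of them is very free. The scheme $M_x$ is smooth of pure dimension $n-2$, and has no ramified members \cite[Theorems 3.3 and 3.4]{Keb}. On each component, $\tau$ is the normalization of a hypersurface \cite[Theorem 1]{HM04}. Let $\mathcal C_x=\tau(M_x)$. Each component of $M_x$ sweeps out a prime divisor $D$. Any two such divisors share a curve, so all lines through $x$ have the same class $\beta$.

If a component of $\mathcal C_x$ is a hyperplane, then Lemma \ref{lem:linear} applies. \emph{We assume from now on that this is not the case.} Then no component of $\mathcal C_x$ is a cone, since the normalization of a nonlinear cone is singular. Moreover $D\cdot\beta>0$. Otherwise, all lines through a general point of $D$ would lie in $D$, and be tangent to a hyperplane there.

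So $D|_D$ is ample. By \cite[III.4.2]{Har}, a multiple of $D$ defines a birational morphism
\[\pi\colon X\longrightarrow Y\]
onto a normal variety, which is an isomorphism near $D$ and makes $D$ ample. In particular, $\pi$ is an isomorphism over the complement of a finite set.

\subsection{Curves through two points}

\begin{lem}\label{lem:short}
Let $C$ be a rational curve through $x$ of degree less than $2$. Its deformations through $x$ sweep out a subvariety of dimension $-K_X\cdot C-1$. Hence $-K_X\cdot C\le n+1$, with equality if and only if a general deformation is very free.
\end{lem}

\begin{proof}
Otherwise, a one-parameter family passes through $x$ and a second point of $X^\circ$. By Lemma \ref{lem:psi}, some member has a node of type $1|2$. Both sides have degree at least $1$, which is impossible.
\end{proof}

\begin{prop}\label{prop:gamma}
Replace $X$ by its blow-up at a very general point. For a suitable ample $H$, the lines through a very general point are unchanged and have degree $1$, and the least degree $s$ of a very free curve satisfies $1<s<2$. If $\gamma$ is the class of a very free curve of degree $s$, then $-K_X\cdot\gamma=n+1$, and there is a prime divisor $F$ with
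\[F\cdot\beta=0<F\cdot\gamma.\]
\end{prop}

\begin{proof}
\step{1}{The bound on $s$.}

We start on the original $X$. Since $D\cdot\beta>0$, the points $x$ and $y$ are joined by a chain of two free lines. Smoothing such chains, we find a family of dimension $n-1$ of irreducible curves of class $2\beta$ through $x$ and $y$. These curves cover $X$. If not, a one-parameter family of them passes through a third point of $X^\circ$. By Lemma \ref{lem:psi}, some member has a node of type $3|12$. One side then joins $x$ to $y$ in degree at most $1$, which is impossible.

Now blow up a very general point, with exceptional divisor $E$. Replace $H$ by $H'=H-\epsilon E$, where $\epsilon>0$ is so small that $H'-(1-\eta)H$ is nef for a given small $\eta>0$. Degrees are discrete, so a free curve of $H'$-degree at most $1$ has $H$-degree $1$, and deforms to a line missing $E$. The curves of class $2\beta$ through the blown-up point give $s<2$. Lemma \ref{lem:short} gives $-K_X\cdot\gamma=n+1$, and $s>1$. We still write $\pi$ for the map to $Y$. We record that
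\begin{equation}\label{eq:join}
\text{\emph{a stable map joining two of $x,y,z$ has degree at least $s$.}}
\end{equation}
If equality holds, it has only one noncontracted component. Indeed, in degree less than $2$ only one noncontracted component can meet $X^\circ$.

\step{2}{If $F$ does not exist, then $\gamma=\frac{n+1}n\beta$.}

Let $C$ be a general very free curve of class $\gamma$. It avoids any given set of codimension two. If it meets a $\pi$-exceptional prime divisor, we take that divisor as $F$. Otherwise, $C$ lies on an irreducible surface $\Sigma$ that avoids the exceptional locus and is a complete intersection of members of $|mD|$. Let $N$ be a divisor with $N\cdot\beta=0$. Then $N|_D\equiv0$, so $N\cdot D\cdot\Sigma=N^2\cdot\Sigma=0$, as $n\ge3$. The Hodge index theorem gives $N\cdot C=0$. Thus $\gamma$ is proportional to $\beta$.

\step{3}{The equality $\gamma=\frac{n+1}n\beta$ is impossible.}

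Assume it holds, so that $s<3/2$. Take the irreducible component of $\overline M_{0,2}(X,\gamma)$ containing $C$, and let $U$ be the fiber of $\ev_1$ over $x$. It has pure dimension $n$, and $\ev_2$ is generically finite on each component. Let $\Gamma=U\cap\Delta_{1|2}$.

A general line $\ell$ meets $\ev_2(\Gamma)$. Otherwise, apply Lemma \ref{lem:tangent} to curves in $U\times_X\ell$ and to the trivial quotient of $TX|_\ell$. It shows that every smooth-domain member of $U$ meeting $\ell$ is tangent there to the kernel of that quotient. But the very free curves of our family through a general point of $\ell$ have general tangent direction, and reach a general point $x$.

Since lines are free, $\ev_2(\Gamma)$ contains a divisor that is positive on $\beta$, hence on $\gamma$. Take $C$ through $y$ and $z$. It meets this divisor, and avoids the locus over which $\ev_2$ is not finite. So there is a curve $B\subset U\times_XC$ that dominates $C$ and contains a point $b_0$ over $\Gamma$.

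Gluing $C$ to the members of $B$ gives stable maps of class $2\gamma$ with $p_1,p_2,p_3$ sent to $x,y,z$. The general one is a union of two very free curves, and the pullback of $TX$ twisted by $-p_1-p_2-p_3$ has no $H^1$ on it. Hence $B$ lies in a complete surface $S$ of such maps, whose general member has smooth domain. On $S$, put
\[
\Theta_1=\sum_{1|23}(s-\delta_1(\Delta))\Delta,\qquad\Theta_2=\sum_{2|13}(s-\delta_2(\Delta))\Delta.
\]
These divisors are effective by \eqref{eq:join}, and $\Theta_1$ contains $b_0$. Lemma \ref{lem:psi} gives $s\psi_1-\Theta_1\equiv s\psi_2-\Theta_2$.

We claim that $\Theta_1$ is disjoint from $\Delta_{2|13}$. Consider a map with nodes of types $1|23$ and $2|13$. The part between the two nodes contains $p_3$, and has degree at most $2s-2<1$. It is therefore contracted to $z$. So the side containing $p_1$ joins $x$ to $z$, and has degree at least $s$. This proves the claim.

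It follows that $\Theta_1\cdot\psi_2=\Theta_1\cdot\Theta_2=0$, and so $\Theta_1^2=s\psi_1\cdot\Theta_1\ge0$. Since $\psi_2$ is big and nef, the Hodge index theorem gives $\Theta_1\equiv0$. This is absurd, as $\Theta_1$ is effective and nonzero.
\end{proof}

\subsection{Straightening the lines}
We work on the blow-up, with $s$, $\gamma$, and $F$ as above. A \emph{marked curve} is a map $f\colon\PP^1\to X$ of class $\gamma$ with
\[f(0)=x,\qquad f(1)=y,\qquad f(\infty)\in F.\]
There are finitely many. Each is transverse to $F$, and has $f^*TX=\OO(2)\oplus\OO(1)^{n-1}$.

The deformations of $f$ with $f(0)=x$ and $f(\infty)\in F$ form a manifold of dimension $n$. On it, both $f\mapsto f(1)$ and $f\mapsto f'(0)$ are \'etale. Indeed, a section of $f^*TX$ with two zeros is tangent to the curve. If it is also tangent to $F$ at $\infty$, it has a third zero, and vanishes. We obtain a germ of an algebraic local biholomorphism
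\[u_f\colon(X,y)\longrightarrow T_xX,\qquad f(1)\longmapsto f'(0).\]

\begin{prop}\label{prop:flat}
The map $u_f$ sends the germ at $y$ of every line into an affine line with direction in $\mathcal C_x$.
\end{prop}

\begin{proof}
Let $\mathcal M$ be the space of three-pointed stable maps of class $\beta+\gamma$ that send $p_1$ to $x$, $p_2$ to $y$, and $p_3$ into $F$. For $i=1,2$, let $G_i\subset\mathcal M$ be the following locus. The point $p_i$ lies on a contracted component, to which a line and a marked curve are attached, and the marked curve carries the other two marked points. A component of $G_1$, respectively $G_2$, is given by a marked curve and a component of $M_x$, respectively $M_y$.

Along $G_i$, the pullback of $TX$ twisted by $-p_1-p_2$ has no $H^1$. So $\mathcal M$ is smooth of dimension $n$ there. The smoothing parameters of the two nodes are part of a coordinate system, and they cut out $G_i$.

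Fix a component $M$ of $M_y$. Let $S$ be the irreducible component of $\mathcal M$ that contains the component $(f,M)$ of $G_2$. Its general member has smooth domain, and is birational onto its image by \eqref{eq:join}. Thus $\psi_1$ and $\psi_2$ are big and nef on $S$. Every statement below also holds with the roles of $p_1$ and $p_2$ exchanged.

\step{1}{Let $\Delta'\subset S$ be a component of $\Delta_{1|23}$ with $\psi_1^{n-1}\cdot\Delta'>0$. For every node of type $1|23$ on its general member, the side containing $p_1$ is a line. Moreover, $\Delta'$ meets $G_1$.}

Let $q$ be such a node, and call the side containing $p_1$ the first side. The second side joins $y$ to $F$. It has degree greater than $1$, because lines through $y$ miss $F$. So the first side has degree less than $s$. It therefore has exactly one noncontracted component $C_1$ that meets $X^\circ$. By Lemma \ref{lem:short}, $C_1$ moves in a family of dimension at most $n-2$ through $x$.

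If $p_1\notin C_1$, then $p_1$ lies on a contracted component with three special points, and $\psi_1|_{\Delta'}\equiv0$. Hence $p_1\in C_1$. After a finite cover of $\Delta'$, the class $\psi_1$ is pulled back from the space of curves $C_1$ with their special points. The image of $\Delta'$ in that space has dimension $n-1$. Every node on $C_1$ other than $q$ maps to $X\smallsetminus X^\circ$, so is determined by $C_1$ up to finitely many choices. It follows that $q$ lies on $C_1$ and moves freely along it.

Letting $q$ tend to $p_1$, we find a member of $\Delta'$ whose second side joins $x$ to $y$. By \eqref{eq:join}, the two sides have degrees $1$ and $s$, and this member lies in $G_1$.

In particular $S$ meets $G_1$, since $\psi_1^{n-1}\cdot\Delta_{1|23}=\psi_1^n>0$.

\step{2}{We have $\psi_1\equiv\psi_2$ on $S$.}

Put $\Theta_1=\sum_{1|23}(\delta_1(\Delta)-1)\Delta$, and define $\Theta_2$ symmetrically. These divisors are effective, and $\psi_1+\Theta_1\equiv\psi_2+\Theta_2$ by Lemma \ref{lem:psi}. Step 1 gives $\psi_1^{n-1}\cdot\Theta_1=0$. By the Khovanskii--Teissier inequality,
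\[
\psi_1^n\ge\psi_1^{n-1}\cdot\psi_2\ge(\psi_1^n)^{(n-1)/n}(\psi_2^n)^{1/n}.
\]
The same holds with the indices exchanged, so all these numbers are equal. Big and nef classes for which the second inequality is an equality are proportional \cite[Theorem D]{BFJ}. Hence $\psi_1\equiv\psi_2$.

\step{3}{The derivative at $p_1$ maps $S$ onto a cone.}

For a member with smooth domain, choose the coordinate in which $(p_1,p_2,p_3)=(0,1,\infty)$, and let $\Phi\in T_xX$ be the derivative at $0$. Then $\Phi=\partial/\kappa$. Here $\partial\in H^0(S,T_xX\otimes\psi_1)$ is the derivative at $p_1$, and $\kappa$ is the section of $\psi_1$ with divisor $\Delta_{1|23}$.

Consider a component $(h,M')$ of $G_1$ in $S$. Let $a$ and $b$ smooth the nodes on the line and on the marked curve $h$, respectively. Trivialize $\psi_1$ locally so that $\kappa=b$. Since $\partial$ vanishes on $G_1$, we can write
\[\partial=a\xi+b\eta.\]
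On $\{b=0\}$, the point $p_1$ lies on a line, so along $G_1$ the vector $\xi$ is a nonzero tangent vector to that line. On $\{a=0\}$, the point $p_1$ lies on $h$, so along $G_1$ we have $\eta=h'(0)$.

Blow up $G_1\cap S$, with exceptional divisor $E$. The formula shows that $\partial$ and $\kappa$ generate $\psi'=\psi_1-E$ along $E$. Hence $\psi'$ is nef: use these sections on curves that meet $E$, and the nefness of $\psi_1$ on the others. The formula also shows that the closure of the image of $\Phi$ contains the affine cone
\[\Lambda=h'(0)+\widehat{\tau(M')},\]
where the hat denotes the cone in $T_xX$.

The strict transform of $\Delta_{1|23}$ is a divisor in $|\psi'|$. On a component that misses $G_1$, we have $\psi'^{\,n-1}=0$ by Step 1. A component that meets $G_1$ maps to $U_x$, by recording the line and the node. There $\psi_1=\sigma+\psi$, and $\sigma$ pulls back to $G_1$. So $\psi'$ is pulled back from $M_x$, which has dimension $n-2$, and again $\psi'^{\,n-1}=0$. Therefore $\psi'^{\,n}=0$, and $\Phi$ is not dominant. The closure of its image is irreducible, so it equals $\Lambda$.

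\step{4}{The map $\Phi$ sends all of $G_2\cap S$ to the vertex $h'(0)$ of $\Lambda$.}

Let $(g,M'')$ be a component of $G_2$ in $S$. The map $\Phi$ is regular near it. Let $y'$ be a point near $y$ on a line $\ell\in M''$. Attach $\ell$ at $y'$ to the deformation of $g$ through $x$ and $y'$. This gives a point of $S$ at which $\Phi=u_g(y')$. So $u_g$ maps the germs of all lines in $M''$ into $\Lambda$. Passing to tangent cones, we get
\[
\deg\tau(M'')\le\operatorname{mult}_{u_g(y)}\Lambda\le\deg\tau(M').
\]
By symmetry, $\deg\tau(M')\le\deg\tau(M'')$. Thus $u_g(y)$ is a point of $\Lambda$ whose multiplicity equals the degree of $\Lambda$. Since $\tau(M')$ is not a cone, the vertex is the only such point.

\step{5}{Conclusion.}

Fix $\ell\in M$. The points of $S$ constructed in Step 4 from $f$ and $\ell$ lie on a complete irreducible curve $B\subset\Delta_{2|13}$, along which the side containing $p_2$ is always $\ell$. As in Step 3, $\psi_2|_B$ is linearly equivalent to the divisor $G_2|_B$. By Step 2, the line bundle $\psi_1|_B(-G_2)$ has degree zero. By Step 4, the coordinates of $\partial-\kappa\,h'(0)$ are sections of this bundle. They are therefore proportional. So $\Phi(B)$, which contains the germ $u_f(\ell)$, lies in an affine line through the vertex of $\Lambda$. That line is contained in $\Lambda$.
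\end{proof}

\subsection{Proof of Theorem \ref{thrm:numerical}}\label{sec:end}
Fix $x$ and $u=u_f$. Proposition \ref{prop:flat} applies at every very general point near $y$, and by continuity at all points near $y$. Two members of $M_y$ with the same tangent direction have the same germ, so they coincide. Any two hypersurfaces in $\PP^{n-1}$ meet, and $M_y$ is smooth. Hence $M_y$ is irreducible, and so is $M_x$. Write $\mathcal C_x=\{P=0\}$, with $P$ irreducible of degree $d\ge2$.

We return to the original $X$ and $H$, and identify $T_xX$ with $\Aff^n\subset Y_P$. Then $u$ takes germs of lines to germs of rulings of the cones $Z_b$. For general $x'$, the divisor swept out by the lines through $x'$ is numerically equivalent to $D$. It contains no $\pi$-contracted curve, so it misses the exceptional locus of $\pi$.

We first continue $u$ along lines. A general line is standard. A general ruling lies in the smooth locus of $Y_P$, and is also standard. Let $\mathcal K$ and $\mathcal K'$ be the manifolds of dimension $2n-3$ that parametrize these standard curves. Let $\mathcal U$ and $\mathcal U'$ be their universal curves, with smooth evaluation maps $e$ and $e'$. The map $u$ induces a biholomorphism between small connected open sets $\Omega\subset\mathcal K$ and $\Omega'\subset\mathcal K'$.

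The normal bundle of a standard curve $\ell$ is $N_\ell=\OO(1)^{n-2}\oplus\OO$, and $n\ge3$. Hence $(\ell,p)\mapsto H^0(N_\ell(-p))$ is a closed embedding of $\mathcal U$ in the Grassmann bundle of $T\mathcal K$, and likewise for $\mathcal U'$. The differential of $\Omega\to\Omega'$ takes a nonempty open subset of $\mathcal U_\Omega$ into $\mathcal U'_{\Omega'}$. By the identity theorem, it induces an isomorphism $\mathcal U_\Omega\simeq\mathcal U'_{\Omega'}$ that takes $\ker de$ to $\ker de'$. So $u$ continues along each line in $\Omega$ as a local biholomorphism.

Let $W$ be the normalization of the Zariski closure of the graph of $u$. Let $W^\circ\subset W$ be the open set where both projections are \'etale, with the preimage of the exceptional locus of $\pi$ removed. We have shown that $W^\circ$ contains complete free curves that lift both a line and a ruling. We deform these curves, and use the irreducibility of $M_{x'}$ and of $\{P=0\}$. It follows that for a general line or ruling, every component of its preimage that dominates it lies in $W^\circ$.

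Let $Y'$ and $Y_P'$ be the normalizations of $Y$ and $Y_P$ in $\CC(W)$. Both contain $W^\circ$ as an open subset. Every prime divisor of $Y$ meets the ample divisor $\pi(D)$, hence meets a general line at a general point of the divisor. The same holds for $Y_P$ and its rulings. Therefore $W^\circ$ meets every prime divisor of $Y'$ and of $Y_P'$.

So $Y_P'\to Y_P$ is \'etale in codimension one. It is an isomorphism, because $\Aff^n$ is simply connected. Next, $Y'$ and $Y_P$ are isomorphic in codimension one and have class group $\mathbb Z$, so they are isomorphic. We obtain a finite map $Y_P\to Y$, which by purity is \'etale over the smooth locus of $Y$.

The preimage of that locus is smooth and contains all but finitely many points of $\Aff^n$, so it is simply connected. Hence $Y=Y_P/G$, where $G$ acts freely outside a finite set. A general $Z_b$ maps into the smooth locus of $Y$. Thus $Y_P$ is smooth along $Z_b$, and $\{P=0\}$ is smooth. By Lemma \ref{lem:quot}, $G$ is trivial, and $X$ is of type (c).\qed

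\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thrm:B}]
Assume (i). If some line through a general point has anticanonical degree at least $n+1$, then Proposition \ref{prop:Pn}(i) applies, by \cite{Keb}. Otherwise we use Theorem \ref{thrm:numerical}.

Conversely, type (a) is clear. For type (b), add a large multiple of a fiber to an ample divisor. The free curves of least degree are then the lines in the fibers. For type (c), let $L$ be the pullback of $\OO(1)$, and let $H_0$ be ample of degree $1$ on a general ruling. Take $H=(1-\eta)L+\eta H_0$ with $\eta>0$ small. A free curve of $H$-degree at most $1$ has $L$-degree at most $1$, by discreteness. By \S\ref{sec:YP}, it deforms to a ruling, which has anticanonical degree $n$.

For the last assertion, use Notation \ref{notn:lines} at the given point $x$, and let $M$ be a component of $M_x$. If $\dim M=n-1$, its members cover $X$. Otherwise $M$ has dimension $n-2$, and lies in a component of the space of pointed lines of dimension at least $2n-2$. That component must dominate $X$. In either case, the least degree of a free curve is $1$. Every free curve of degree $1$ specializes to a line through $x$, so (i) holds.
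\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm:A}]
In both parts $\sh(\bigwedge^rTX;x)>0$, so $-K_X$ is positive on every curve through $x$. By bend and break \cite[II.5.14]{Kol}, the point $x$ lies on a rational curve. We use Notation \ref{notn:lines}. For every rational curve $C$ through $x$, we have $a_n\ge2$, and \eqref{eq:sesh} gives
\begin{equation}\label{eq:split}
a_1+\dots+a_r\ge\sh(\wed^rTX;x)\cdot\operatorname{mult}_xC.
\end{equation}
A ramified line has $a_n\ge3$ and $\operatorname{mult}_xC\ge2$. If its anticanonical degree is $n+1$ and $r<n$, it also has $a_1+\dots+a_r\le r-1$.

(1) By \eqref{eq:split} we have $a_1+\dots+a_r\ge c_r$, so $-K_X\cdot C\ge n+1$. For lines, equality holds by \eqref{eq:dim}. The previous paragraph shows that no member of $M_x$ is ramified. Apply Proposition \ref{prop:Pn}(i).

(2) Now $a_1+\dots+a_r\ge c_r-1\ge1$, so $a_r\ge1$ and $-K_X\cdot C\ge n$. If $k=\CC$, apply Theorem \ref{thrm:B}.

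Let $n\ge5$ and $r\le n-2$. If $-K_X\cdot C=n$, then $a_n=2$ and $a_{r+1}=\dots=a_{n-1}=1$, so $C$ has the standard splitting. If all lines through $x$ have anticanonical degree $n$, we apply Theorem \ref{thrm:standard}. Otherwise they all have anticanonical degree $n+1$. If $r\ge3$, a ramified line would give $r-1>2(r-2)$, which is false. So Proposition \ref{prop:Pn}(i) applies. If $r=2$, then $a_1<0$ would give $a_2\ge2$ and $n+1\ge2n-3$, which is false. So Proposition \ref{prop:Pn}(ii) applies.

Finally, suppose that $X$ has Picard number one. Type (b) is then impossible. In type (c), the morphism is an isomorphism, so $Y_P$ is smooth and $d=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
The listed varieties satisfy the inequality by Examples \ref{ex:PQ} and \ref{ex:blowup}. Conversely, Picard number one is covered by Theorem \ref{thrm:A}. In higher Picard number, specialization to $x$ and the ampleness of $-K_X$ show that all free rational curves have anticanonical degree at least $n$. The minimum is $n$, since $X\not\simeq\PP^n$. By \cite[Theorem 1.4]{CD}, a Fano manifold of Picard number at least two with this property is one of the listed blow-ups.

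On such a blow-up, the exceptional divisor is covered by rational curves of anticanonical degree less than $n$. So is the strict transform of the hyperplane, if the center has degree at least $2$. Thus $x$ lies off some hyperplane that contains the center, and Example \ref{ex:blowup} gives the value $c_r-1$.
\end{proof}

\end{document}
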